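\documentclass[10pt]{amsart}
\usepackage{amsmath,amsthm,amssymb}
\usepackage{hyperref}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\E}{\mathbf{E}}
\newcommand{\Prob}{\mathbf{P}}
\newcommand{\LL}{\mathcal{L}}
\newcommand{\BB}{\mathcal{B}}
\newcommand{\NN}{\mathcal{N}}
\newcommand{\RR}{\mathcal{R}}
\newcommand{\MM}{\mathcal{M}}
\newcommand{\PP}{\mathcal{P}}
\newcommand{\SL}{\mathrm{SL}}
\newcommand{\GL}{\mathrm{GL}}
\newcommand{\Lip}{\operatorname{Lip}}
\newcommand{\diam}{\operatorname{diam}}
\newcommand{\eps}{\varepsilon}
\newcommand{\ip}[2]{\langle #1,#2\rangle}
\swapnumbers
\newtheorem{Theorem}[subsection]{Theorem}
\newtheorem{Lemma}[subsection]{Lemma}
\newtheorem{Proposition}[subsection]{Proposition}
\newtheorem{Corollary}[subsection]{Corollary}

\begin{document}

\title[Porter's theorem in higher dimension]{Brun's algorithm with a fixed denominator and Porter's theorem in higher dimension}
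\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We study Brun's multidimensional Euclidean algorithm on the rational points of dimension $d\geq2$ with one given denominator $q$. For every $q$, we evaluate the mean of an arbitrary bounded multiplicative function of the digits, with a power saving. The number of steps therefore obeys the analogue of the Heilbronn--Porter formula, for all moments; it satisfies a Gaussian local limit theorem; and it is equidistributed in residue classes. We also count asymptotically the points of denominator $q$ with bounded partial quotients.

The proof combines transfer operators, Kazhdan's property (T), and an estimate for the equation $u_0v_0+\dots+u_dv_d=q$ with arbitrary weights on $u$.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

\subsection{Historical perspective}
Let $L(a/q)$ be the number of divisions performed by Euclid's algorithm on the pair $(q,a)$. Heilbronn \cite{Hei} found its average order for each denominator $q$, and Porter \cite{Po} sharpened the result to
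\begin{equation*}
\frac1{\varphi(q)}\sum_{\substack{1\leq a\leq q\\(a,q)=1}}L(a/q)=\frac{12\log2}{\pi^2}\log q+\mathrm{const}+O(q^{-1/6+\eps}).\tag{$*$}
\end{equation*}
Much finer information is available if the denominator is allowed to vary. Hensley \cite{Hy}, and then Baladi and Vall\'ee \cite{BV}, showed that $L$ is asymptotically Gaussian among the fractions with $q\leq X$. The second proof rests on an expansion of the shape
\begin{equation*}
\text{mean of }e^{wL}=A(w)X^{-\kappa(w)}\bigl(1+O(X^{-\delta})\bigr),\qquad w\text{ near }0.\tag{$**$}
\end{equation*}

One of the classical extensions of Euclid's algorithm to three or more integers is due to Brun \cite{Br}. Its average behaviour was determined by Berth\'e, Lhote and Vall\'ee \cite{BLV}. Central limit and large deviation theorems were obtained by Berth\'e, Cantrell, Lee and Pollicott \cite{BCLP}. These results involve an average over the denominator. The problem of Heilbronn and Porter, in which the denominator is fixed, appears to have remained open for this algorithm in every dimension $d\geq2$.

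We solve it here in a strong form: an expansion like $(**)$ holds for each denominator separately.

\subsection{The algorithm}
Fix $d\geq2$, put $n=d+1$, and let
$$\mathcal C=\{v\in\R^n:\ v_0\geq v_1\geq\dots\geq v_d\geq0\}.$$
Suppose that $v\in\mathcal C$ and $v_1>0$. One step of Brun's algorithm divides $v_0$ by $v_1$, with quotient $m\geq1$, and replaces $v_0$ by the remainder. It then restores the decreasing order, placing the remainder ahead of any entries equal to it. If the remainder lands in position $j\in\{1,\dots,d\}$, the \emph{digit} of the step is $a=(m,j)$.

A primitive integral vector $x\in\mathcal C$ reaches $e_0=(1,0,\dots,0)$ after a finite number $L(x)$ of steps. Let
$$\Omega_q=\{x\in\mathcal C\cap\Z^n:\ x\text{ primitive},\ x_0=q\}.$$
This is the set of rational points of exact denominator $q$ in a $d$-simplex. We write $\Prob_q$ and $\E_q$ for the uniform probability and the mean on $\Omega_q$.

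\subsection{Statement of results}
A \emph{weight} is a complex function $\omega$ on the set of digits with $|\omega|\leq1$. The weights form a compact space under pointwise convergence. If $x$ has digits $a_1,\dots,a_{L(x)}$, we put $\omega(x)=\prod_i\omega(a_i)$.

\begin{Theorem}\label{main}
Let $d\geq2$. There exist $\delta>0$, a compact neighbourhood $\NN$ of the constant weight $1$, and continuous functions $A,\kappa:\NN\to\C$, such that for all $q\geq1$ and all weights $\omega$,
$$\E_q\,\omega(x)=\begin{cases}A(\omega)\,q^{-\kappa(\omega)}+O(q^{-\delta}),&\omega\in\NN,\\ O(q^{-\delta}),&\omega\notin\NN.\end{cases}$$
Here $A(1)=1$, $\kappa(1)=0$, and $\Re\kappa(\omega)>0$ for $\omega\neq1$. The implied constants depend only on $d$.
\end{Theorem}

In particular, the main term does not depend on the factorization of $q$. Constant weights give the distribution of the number of steps.

\begin{Corollary}\label{steps}
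There are positive constants $\mu,\varsigma,\delta$, depending only on $d$, such that the following hold for all $q\geq2$.
\begin{enumerate}
\item For each $k\geq1$ there is a polynomial $P_k$ of degree $k$ with
$$\E_qL^k=P_k(\log q)+O_k(q^{-\delta}).$$
Up to $O(q^{-\delta})$, the mean of $L$ is $\mu\log q+\mathrm{const}$ and its variance is $\varsigma^2\log q+\mathrm{const}$.
\item Uniformly in $k\in\Z$,
$$\Prob_q(L=k)=\frac1{\varsigma\sqrt{2\pi\log q}}\exp\Bigl(-\frac{(k-\mu\log q)^2}{2\varsigma^2\log q}\Bigr)+O\Bigl(\frac1{\log q}\Bigr).$$
\item For each $r\geq1$ there is $\delta_r>0$ with $\Prob_q(L\equiv b\bmod r)=1/r+O(q^{-\delta_r})$ for all $b$.
\end{enumerate}
\end{Corollary}

Weights with values in $\{0,1\}$ give the analogue of Zaremba's conjecture for Brun's algorithm, together with an asymptotic formula.

\begin{Corollary}\label{bounded}
For every sufficiently large $Z$ there are $c_Z,\kappa_Z>0$, with $\kappa_Z\to0$ as $Z\to\infty$, such that
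$$\Prob_q(\text{all quotients are at most }Z)\sim c_Z\,q^{-\kappa_Z}$$
as $q\to\infty$ through all the integers.
\end{Corollary}

\subsection{About the proof; a bilinear estimate}
If the expansion of $x\in\Omega_q$ is cut in two, the condition $x_0=q$ becomes an equation $\ip uv=q$, in which $u\in\Z^n$ records the first part and $v\in\Z^n$ the second. This leads to the sums
$$\BB_q(\alpha,\beta)=\sum_{\substack{u,v\in\Z^n\\ \ip uv=q}}\alpha(u)\beta(v).$$
For $\beta$ supported in a ball of radius $O(V)$, put
\begin{equation}\label{star}
\|\beta\|_*=\sup_{r,b,W}V^{-n}\Bigl|\sum_{v\equiv b\bmod r}\beta(v)W(v/V)\Bigr|,
\end{equation}
where $r\geq1$, $b\in\Z^n$, and $\|W\|_{C^4(\R^n)}\leq1$. The next result says that a function which is small in this sense does not correlate with any $\alpha$.

\begin{Theorem}\label{bilinear}
For each $n\geq3$ there is $c\in(0,1)$ with the following property. Let $U,V\geq2$, let $q\in[UV,2UV]$ be an integer, and suppose that $K=V^2/U$ lies in $[1,V^c]$. Let $|\alpha|,|\beta|\leq1$, with $\alpha$ supported on $|u|\leq CU$ and $\beta$ supported on primitive vectors with $|v|\leq CV$. Then
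$$\BB_q(\alpha,\beta)\ll_{n,C,\eps}q^{n-1+\eps}\bigl(K^{-1}+\|\beta\|_*\bigr)^c.$$
\end{Theorem}

\subsection{Scope of the method}
\subsubsection{The case $d=1$}
We prove nothing about Euclid's algorithm itself. When $n=2$, a typical $u$ is paired with about $V/U$ vectors $v$, and a typical $v$ with about $U/V$ vectors $u$. These numbers cannot both be large, so the averaging behind Theorem \ref{bilinear} is absent.

\subsubsection{Other algorithms}
We use in an essential way that $u$ determines the first part of the expansion up to a bounded ambiguity (Lemma \ref{dual}). We have no such statement for the Jacobi--Perron algorithm, and do not treat it.

\subsection{Connection to existing work}
For fixed denominators and $d=1$, see also Bykovskii \cite{By}, David and Shapira \cite{DS}, and Aistleitner, Borda and Hauke \cite{ABH}.

Several of our tools come from earlier work. Cutting a word in two to create a bilinear form is a central device of Bourgain and Kontorovich \cite{BK}. We estimate that form by Linnik's dispersion method \cite{Li} and Weil's bound. The treatment of transfer operators at high frequency is Dolgopyat's \cite{Do}, in the version of \cite{BV}. Transfer operators twisted by congruence representations, and the use of expansion to bound them, go back to Bourgain, Gamburd and Sarnak \cite{BGS}; see also \cite{MOW}. The convergence of Brun's algorithm and the existence of a dual algorithm are classical \cite{AN,Sch}; we prove the forms of them that we need.

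\subsection{Organization of the paper}
We sketch the argument for $d=2$ in \S\ref{overview}. The combinatorics of the algorithm is set out in \S\ref{words}. In \S\ref{transfer} we obtain estimates on average over the denominator. Theorem \ref{bilinear} is proved in \S\ref{equation}, independently of the algorithm. In \S\ref{compare} we show that neighbouring denominators have the same statistics, and \S\ref{proofs} completes the proofs.

\section{An overview of the proof for three integers}\label{overview}
Let $d=2$. There are about $q^2$ points in $\Omega_q$, and about $U^3$ strings of digits whose matrix has size $U$. Counting lattice points can therefore describe the expansion only until $U$ reaches $q^{2/3}$. Beyond that stage, the digits already seen essentially determine the rest.

We cut just before this happens, at $U=q^{2/3-\eta}$. The remaining vector $v$ has size $V=q^{1/3+\eta}$, and the sum of $\omega(x)$ over $\Omega_q$ becomes $\BB_q(\alpha,\beta)$ with $\beta(v)=\omega(v)$. There are then three steps.
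\begin{enumerate}
\item[(A)] Transfer operators show that $\beta$ is evenly distributed among the primitive residue classes to every modulus. Hence $\beta=\beta^\sharp+\beta^\flat$, where $\beta^\sharp$ is a smooth function restricted to primitive vectors and $\|\beta^\flat\|_*$ is small.
\item[(B)] Theorem \ref{bilinear} removes $\beta^\flat$.
\item[(C)] After normalization, $\BB_q(\alpha,\beta^\sharp)$ varies slowly with $q$. So $\E_q\omega$ is close to its average over a short interval of denominators, and transfer operators evaluate that average.
\end{enumerate}

In step (B), Cauchy's inequality leads us to count the vectors $u$ with $\ip uv=\ip u{v'}=q$. They lie on a line, with spacing about $V^2$, which is slightly larger than $U$. The count thus has no asymptotic formula for an individual pair $(v,v')$. Its fluctuations are described by modular inverses to the modulus $v_1v_2'-v_2v_1'$.The variables $v_0$ and $v_0'$ each range only up to the square root of this modulus. Together, however, they run through a complete system of residues. Two further applications of Cauchy's inequality therefore produce complete sums, to which Weil's bound applies.

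\section{Words and their matrices}\label{words}

\subsection{Notation}\label{notation}
Coordinates are indexed by $0,\dots,d$, and $e(t)=e^{2\pi it}$. We put $J_k(r)=r^k\prod_{p\mid r}(1-p^{-k})$. By M\"obius inversion,
\begin{equation}\label{size}
|\Omega_q|=J_d(q)/d!+O(q^{d-1}),\qquad |\Omega_q|\asymp q^d.
\end{equation}
Implied constants may depend on $d$, on $\eps$ and on fixed cutoff functions, but never on a weight or a representation. The letter $C$ denotes constants of the same kind.

We use the following facts from the geometry of numbers. A lattice with successive minima $\lambda_1\leq\dots\leq\lambda_l$ has covolume $\asymp\prod\lambda_i$ and a basis of vectors of length $\ll\lambda_l$. Any translate of it has $\ll\prod(1+X/\lambda_i)$ points in a ball of radius $X$. The integral vectors orthogonal to a primitive sublattice of $\Z^n$ form a lattice of the same covolume.

\subsection{Inverse branches}
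To the digit $a=(m,j)$ corresponds the matrix $B_a\in\GL_n(\Z)$ given by
$$B_ay=(my_0+y_j,\ y_0,\dots,y_{j-1},\ y_{j+1},\dots,y_d).$$
It maps $\mathcal C$ into itself, and likewise the interior $\mathcal C^\circ$. If $y\in\mathcal C^\circ$, then one step of the algorithm takes $B_ay$ to $y$, with digit $a$.

We use the same letter $M$ for a word $a_1\cdots a_k$, of length $|M|=k$, and for its matrix $B_{a_1}\cdots B_{a_k}$. We put $\omega(M)=\prod\omega(a_i)$. Appending the digit $(m,j)$ changes the columns of $M$ by the rule
\begin{equation}\label{columns}
(c_0,\dots,c_d)\longmapsto(mc_0+c_1,\ c_2,\dots,c_j,\ c_0,\ c_{j+1},\dots,c_d).
\end{equation}
Let $u=u(M)$ be the top row of $M$. It is primitive and evolves by the same rule. Hence $0\leq u_i\leq u_0$, and
\begin{equation}\label{comparable}
u_0v_0\leq\ip uv=(Mv)_0\leq nu_0v_0\qquad(v\in\mathcal C).
\end{equation}

\begin{Lemma}\label{dual}
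At most $(2d)^{2d}$ words have a given top row.
\end{Lemma}

\begin{proof}
Call a row \emph{special} if $u_1=0$, or if $u_i=u_0$ for some $i\geq1$. The empty word has a row with $d$ zeros. A step of \eqref{columns} with $u_1=0$ removes a zero, and no step creates one. Only such a step can produce a row with $u_i=u_0$. So at most $2d$ proper prefixes of a word have a special row.

Suppose that $u'$ comes from $u$ by appending $(m,j)$. Then $u_0=u'_j=\max_{i\geq1}u'_i$, while $u_1\equiv u_0'\bmod u_0$ and $0\leq u_1\leq u_0$. Given $u'$, this leaves at most $2d$ possibilities for $(u,m,j)$. If one of them has $u$ non-special, it is the only one. Thus, in reading a word backwards from its top row, we meet at most $2d$ choices, each among at most $2d$ alternatives.
\end{proof}

Let $\Delta=\{x\in\mathcal C:x_0=1\}$, and define $h_M:\Delta\to\Delta$ by $h_M(x)=Mx/\ip ux$. Its Jacobian is $\ip ux^{-n}$. For each $k$, the sets $h_M(\Delta)$ with $|M|=k$ tile $\Delta$ up to a null set.

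\begin{Lemma}\label{contract}
There is $\vartheta<1$ such that $\Lip h_M\ll\vartheta^{|M|}$ and $u_0(M)\gg\vartheta^{-|M|/2}$. Moreover,
\begin{equation}\label{sums}
\sum_{|M|=k}u_0^{-n}\asymp1,\qquad\sum_{|M|=k}u_0^{-\sigma}\ll e^{C(n-\sigma)k}\quad(n-1\leq\sigma\leq n).
\end{equation}
\end{Lemma}

\begin{proof}
Write $\diam M$ for the diameter of $h_M(\Delta)$. Given $x'\in\Delta$, the linear map $x\mapsto Mx-\ip uxh_M(x')$ vanishes at $x'$ and is $O(u_0\diam M)$ on $\Delta$. Its norm is therefore $O(u_0\diam M)$, and it follows that $\Lip h_M\ll\diam M$. Since Lipschitz constants are submultiplicative, the first assertion will follow if $\diam M\to0$ uniformly as $|M|\to\infty$.

Suppose not. If $M'$ is a subword of $M$, then $\diam M\ll\diam M'$; also $\diam B_{(m,j)}\ll1/m$. So for some $\eps_0>0$ there are infinite sequences of digits all of whose finite subwords have diameter at least $\eps_0$, and they form a subshift on a finite alphabet. Choose a uniformly recurrent sequence in it. Let $J$ be the largest value of $j$ in this sequence; it occurs with bounded gaps.

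The matrices of this sequence are block diagonal, with the identity in the coordinates beyond $J$. Consider the other block. Under \eqref{columns}, a column in one of the positions $1,\dots,J$ never moves to the right. Each digit with $j=J$ either moves it to the left or adds it to $c_0$. After $J$ such digits $c_0$ is therefore strictly positive, and after $2J$ of them the whole block is.

Our sequence is thus a concatenation of words from a finite set, each with a positive block. Positive matrices contract Hilbert's projective metric, so the directions of $c_0,\dots,c_J$ tend to a common limit. Since $|c_0|\to\infty$ and the remaining columns are constant, the diameters tend to zero. This is a contradiction.

The bound for $u_0$ follows by taking Jacobians, and the first estimate in \eqref{sums} follows from the tiling. The second holds for $\sigma=n-1\geq2$, because $u_0$ is at least the product of the quotients. H\"older's inequality gives it in general.
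\end{proof}

In particular, $L(x)\ll\log 2x_0$.

\subsection{Roots}\label{roots}
Let $\PP$ be the set of primitive integral vectors in $\mathcal C^\circ$. Call $z\in\PP$ a \emph{root} if one step of the algorithm takes it out of $\mathcal C^\circ$. Every $v\in\PP$ is uniquely of the form $Mz$, with $M$ a word and $z$ a root. All such pairs occur, and $\omega(v)=\omega(M)\omega(z)$.

For a root, $z_0$ is congruent modulo $z_1$ to one of $0,z_2,\dots,z_d$. The number of roots with $z_0\leq X$ is therefore $\ll\sum_{z_1\leq X}z_1^{d-1}X/z_1\ll X^d$. Consequently $\sum_zz_0^{-\sigma}$ converges for $\sigma>n-1$.

\section{Transfer operators: estimates on average}\label{transfer}

\subsection{Definitions}
Let $\rho$ be a unitary representation of $\GL_n(\Z)$, and let $s=\sigma+it$ with $n-1\leq\sigma\leq n+1$. On Lipschitz functions from $\Delta$ to the space of $\rho$, define $\LL=\LL_{s,\omega,\rho}$ by the case $k=1$ of the formula
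$$\LL^kf(x)=\sum_{|M|=k}\omega(M)\ip ux^{-s}\rho(M)^{-1}f(h_Mx).$$
The formula then holds for all $k$. The operator is holomorphic in $s$, and jointly continuous in $(s,\omega)$ for the operator norm. For $\sigma\geq n$, Lemma \ref{contract} gives
\begin{equation}\label{LY}
\|\LL^kf\|_\infty\ll\|f\|_\infty,\qquad\Lip(\LL^kf)\ll|s|\,\|f\|_\infty+\vartheta^k\Lip f.
\end{equation}
For $\sigma<n$ these bounds hold with an extra factor $e^{C(n-\sigma)k}$. For $\sigma>n$ they hold with an extra factor $\vartheta^{(\sigma-n)k/2}$, so the spectral radius is less than $1$.

Let $\LL_0$ be the operator with $s=n$, $\omega=1$ and $\rho$ trivial. It preserves integrals over $\Delta$. By \eqref{sums} and \eqref{LY}, a limit point of the Ces\`aro means of $\LL_0^k1$ is a Lipschitz function $\varphi\asymp1$ with $\LL_0\varphi=\varphi$. We normalize it so that $\int\varphi=1$.

\begin{Lemma}\label{peripheral}
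Let $\rho$ be trivial and $\sigma=n$. Suppose that $\LL f=\lambda f$, with $|\lambda|=1$ and $f\neq0$. Then $t=0$, the weight $\omega$ is the constant $\lambda$, and $f$ is a multiple of $\varphi$.
\end{Lemma}

\begin{proof}
We have $|f|\leq\LL_0|f|$, and the two sides have the same integral, so they are equal. If $|f|/\varphi$ is maximal at $x$, it is then maximal at all the points $h_Mx$, which are dense. We may thus assume that $F=f/\varphi$ has modulus $1$. Equality in the triangle inequality gives
$$\omega(M)\ip ux^{-it}F(h_Mx)=\lambda^{|M|}F(x)$$
for all $M$ and $x$. Take $M=(m,1)^k$ and let $k\to\infty$. We obtain $F(x)=F(e_0)(1+\theta_mx_1)^{-it}$, where $\theta_m=(\sqrt{m^2+4}-m)/2$. Comparing $m=1$ with $m=2$ shows that $t=0$. Then $F$ is constant, and so $\omega\equiv\lambda$.
\end{proof}

For $\rho$ trivial and $\sigma=n$, the bounds \eqref{LY} imply that $\LL$ has bounded powers and, by Hennion's theorem \cite{Hen}, essential spectral radius at most $\vartheta$. Lemma \ref{peripheral} therefore describes its entire spectrum on the unit circle. In particular, after increasing $\vartheta<1$,
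\begin{equation}\label{gap}
\LL_0^kf=\varphi\int f+O\bigl(\vartheta^k(\|f\|_\infty+\Lip f)\bigr).
\end{equation}

\begin{Lemma}[High frequencies]\label{high}
There are $t_0,\delta>0$ such that, for all $\omega$ and $\rho$, for $|t|\geq t_0$ and for $\sigma\geq n-\delta$, the operator $1-\LL$ is invertible and
\begin{equation}\label{resolvent}
\|(1-\LL)^{-1}f\|_\infty\ll(1+|t|)(\|f\|_\infty+\Lip f).
\end{equation}
\end{Lemma}

\begin{proof}
We use the norm $\|f\|_t=\|f\|_\infty+|t|^{-1}\Lip f$. Choose $k\asymp\log|t|$ so large that $\vartheta^k$ and $e^{-k}$ are at most $|t|^{-10}$. Suppose first that $\sigma\geq n$, and let $\|f\|_t\leq1$. Then
$$\LL^kf(x)=\sum_{|M|=k}\ip ux^{-s}\xi_M+O(|t|^{-9}),$$
where the vectors $\xi_M$ have norm at most $1$ and do not depend on $x$.

Put $\hat u=u/u_0$. For two top rows $u,u'$, let $\Phi(x)=\log\ip{\hat u}x-\log\ip{\hat u'}x$. For fixed $x$, the map $\hat u\mapsto(\hat u_i/\ip{\hat u}x)_{i\geq1}$ is uniformly bi-Lipschitz. Hence $|\nabla\Phi|\asymp|\hat u-\hat u'|$, and the second derivatives of $\Phi$ are $O(|\hat u-\hat u'|)$. One integration by parts gives
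$$\int_\Delta\ip ux^{-s}\ip{u'}x^{-\bar s}dx\ll(u_0u_0')^{-n}\min\Bigl(1,\frac1{|t|\,|\hat u-\hat u'|}\Bigr).$$

Fix $u'$ and consider the words of length $k$ with $|\hat u-\hat u'|\leq|t|^{-1/2}$. They all have $u_0\gg|t|^5$. By Lemma \ref{dual}, there are $O((u_0|t|^{-1/2})^d)$ of them for each value of $u_0$. The sum of $u_0^{-n}$ over those with $u_0\leq e^{C'k}$ is thus $O(k|t|^{-d/2})$. If $C'$ is large, the others contribute $O(e^{-k})$, by \eqref{sums} with $\sigma=n-1$. Expanding the square, we conclude that
$$\int_\Delta\|\LL^kf(x)\|^2dx\ll|t|^{-1/2}.$$

Pointwise we have $\|\LL^{2k}f\|\leq\LL_0^k\|\LL^kf\|$, and by \eqref{gap} this is $O(|t|^{-1/4})$. A further use of \eqref{LY} gives $\|\LL^{3k}\|_t\ll|t|^{-1/4}$.

Now keep $k$ and the norm fixed, and let $s$ vary in the rectangle $n-\frac12\leq\Re s\leq n$, $|\Im s-t|\leq1$. The function $\log\|\LL^{3k}\|_t$ is subharmonic. It is at most $C\log|t|$ throughout, and at most $-\frac14\log|t|+C$ on the right edge. By the two-constants theorem, $\|\LL^{3k}\|_t\leq\frac12$ at $\sigma+it$ for $\sigma\geq n-\delta$, provided that $\delta$ is small and $t_0$ is large. Finally, $\sum_{i<3k}\|\LL^i\|_t\ll|t|$ for small $\delta$, and \eqref{resolvent} follows.
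\end{proof}

\begin{Lemma}[Low frequencies]\label{low}
After decreasing $\delta$, the conclusion of Lemma \ref{high} also holds for $|t|\leq t_0$, provided that $\rho$ has no nonzero vector fixed by $\SL_n(\Z)$.
\end{Lemma}

\begin{proof}
Let $\mathcal F$ be the set of words of length $2$ with quotients in $\{1,2\}$. We claim that the group $\Gamma$ generated by the matrices $M'M^{-1}$, for $M,M'\in\mathcal F$, is $\GL_n(\Z)$.

Write $B_{(m,j)}=E^mP_j$, where $E$ adds coordinate $1$ to coordinate $0$ and $P_j$ permutes the coordinates. Words with the same second digit show that $\Gamma$ contains $E$ and the matrices $P_{j+1}P_j^{-1}$, which are the transpositions $(0\;i)$ for $2\leq i\leq d$. Words with first digit $(1,1)$ show that $\Gamma$ also contains their conjugates by $P_1=(0\;1)$. As $d\geq2$, we obtain all permutations, and the claim follows.

Since $n\geq3$, the group $\SL_n(\Z)$ has property (T) \cite{BHV}: in a unitary representation without invariant vectors, every unit vector is moved a distance $\gg1$ by some elementary matrix. Each elementary matrix is a commutator of two others. So no unit vector $\xi$ can be an approximate eigenvector of all the generators of $\Gamma$. That is, there is $\eps_1=\eps_1(n)>0$ such that, for each $\xi$, some $M,M'\in\mathcal F$ satisfy
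$$|\ip{\rho(M)^{-1}\xi}{\rho(M')^{-1}\xi}|\leq1-\eps_1.$$
For $p,p'>0$ and scalars $|z|\leq p$, $|z'|\leq p'$, we then have
\begin{equation}\label{cancel}
\|z\rho(M)^{-1}\xi+z'\rho(M')^{-1}\xi\|\leq p+p'-\eps_1\frac{pp'}{p+p'}.
\end{equation}

Let $\sigma\geq n$ and put $\widetilde\LL F=\varphi^{-1}\LL(\varphi F)$. Then $\widetilde\LL^{k+2}F(x)$ is a sum over words $NM$, with $|N|=k$ and $|M|=2$. The scalar coefficient of each term is bounded by
$$p_{NM}(x)=\ip{u(NM)}x^{-n}\varphi(h_{NM}x)/\varphi(x).$$
These numbers have sum $1$, and $p_{NM}\asymp u_0(N)^{-n}$ for $M\in\mathcal F$. Replace $F(h_{NM}x)$ by $F(h_Ne_0)$, and apply \eqref{cancel} once for each $N$. By \eqref{sums},
$$\|\widetilde\LL^{k+2}F\|_\infty\leq(1-\eps_2)\|F\|_\infty+O(\vartheta^k\Lip F),$$
with $\eps_2>0$ independent of $k$.

Combine this with \eqref{LY}, choosing first $\eps_3$ small and then $k$ large. For the norm $\|F\|_\infty+\eps_3\Lip F$, the operator $\widetilde\LL^{k+2}$ has norm at most $1-\eps_2/2$. Its derivative in $s$ is bounded uniformly in $\omega$ and $\rho$, so it remains a uniform contraction for $\sigma\geq n-\delta$.
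\end{proof}

\subsection{The pole}\label{pole}
Let $\rho$ be trivial. By Lemma \ref{peripheral}, the only point $(s,\omega)$ with $\sigma\geq n$ at which $1-\LL$ fails to be invertible is $(n,1)$. Near that point $\LL$ has a simple dominant eigenvalue $\lambda(s,\omega)$, and
$$-\partial_s\lambda(n,1)=\int_\Delta\sum_{a=(m,j)}\frac{\log(m+x_j)}{(m+x_j)^n}\varphi(h_ax)\,dx=:\frac1\mu>0.$$
Rouch\'e's theorem, compactness and Lemma \ref{high} now provide a small $\delta_0>0$, then a compact neighbourhood $\NN$ of $1$, and then $\delta_1\in(0,\delta_0]$, with the following properties.
\begin{itemize}
\item[-] For $\omega\in\NN$, the resolvent $(1-\LL)^{-1}$ has exactly one pole in $\sigma\geq n-\delta_0$. It is simple and lies at $n-\kappa(\omega)$, where $\kappa$ is continuous and $|\kappa|\leq\delta_0/2$. The bound \eqref{resolvent} holds in this region outside the disc $|s-n|<\delta_0$.
\item[-] For $\omega\notin\NN$, there is no pole in $\sigma\geq n-\delta_1$, and \eqref{resolvent} holds there.
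\end{itemize}
We have $\kappa(1)=0$, and $\Re\kappa>0$ elsewhere. We may take $\delta_0$ smaller than $\frac12$ and smaller than the $\delta$ of Lemma \ref{low}.

\begin{Proposition}\label{average}
Fix a compact interval $I\subset(0,\infty)$, and let $V\geq1$.
\begin{enumerate}
\item Suppose that $W(y)$ vanishes unless $y_0\in I$. For every $r\geq1$ and every primitive class $b\in(\Z/r\Z)^n$,
$$\sum_{\substack{v\in\PP\\v\equiv b\bmod r}}\omega(v)W(v/V)=\frac1{J_n(r)}\sum_{v\in\PP}\omega(v)W(v/V)+O(\|W\|_{C^4}V^{n-\delta_1}).$$
\item Let $\phi$ be supported in $I$, with Mellin transform $\tilde\phi$. For $\omega\in\NN$ and $\kappa=\kappa(\omega)$,
$$\sum_{v\in\PP}\omega(v)\phi(v_0/V)=R(\omega)\tilde\phi(n-\kappa)V^{n-\kappa}+O(\|\phi\|_{C^4}V^{n-\delta_1}),$$
where $R$ is continuous and $R(1)>0$. For $\omega\notin\NN$ the main term is absent.
\end{enumerate}
\end{Proposition}

\begin{proof}
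Put $f_s(x)=\int_0^\infty W(yx)y^{s-1}dy$ for $x\in\Delta$. Its Lipschitz norm is $O(|s|^{-3}\|W\|_{C^4})$. Let $\rho$ be the permutation representation on the $J_n(r)$ primitive classes modulo $r$, with the counting $\ell^2$ norm, and let $\chi$ be a function on these classes. By Mellin inversion and \S\ref{roots},
$$\sum_{v\in\PP}\omega(v)\chi(v)W(v/V)=\int_{\sigma=n+1}\sum_{z\text{ root}}\frac{\omega(z)}{z_0^s}\Bigl[(1-\LL)^{-1}(f_s\chi)\Bigl(\frac z{z_0}\Bigr)\Bigr](z\bmod r)\,\frac{V^sds}{2\pi i}.$$

For (1), take $\chi=1_b-1/J_n(r)$, which has norm at most $1$. The group $\SL_n(\Z)$ is transitive on the primitive classes, so $\chi$ lies in a subrepresentation without invariant vectors. Lemmas \ref{high} and \ref{low} allow us to move the contour to $\sigma=n-\delta_1$.

For (2), take $r=1$, $\chi=1$ and $W(y)=\phi(y_0)$, and use \S\ref{pole}. The residue is continuous in $\omega$ by dominated convergence. Finally $R(1)>0$, because $\PP$ has positive density.
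\end{proof}

\section{The bilinear equation: proof of Theorem \ref{bilinear}}\label{equation}

\subsection{Dispersion}
Choose a smooth, compactly supported $\Psi\geq0$ which is at least $1$ on the ball of radius $C$. By Cauchy's inequality,
\begin{equation}\label{CS}
|\BB_q(\alpha,\beta)|^2\ll U^n\sum_{v,v'}\beta(v)\overline{\beta(v')}\RR(v,v'),\qquad\RR(v,v')=\sum_{\ip uv=\ip u{v'}=q}\Psi(u/U).
\end{equation}
We measure the sum against $\Sigma=U^{n-2}V^{2n-2}$, noting that $U^n\Sigma\asymp q^{2n-2}$. Throughout this section $|v|,|v'|\leq CV$, and exponents $O(1)$ depend only on $n$.

If $v,v'$ are linearly dependent and $\RR\neq0$, then $v=v'$. For primitive $v$ we have $\RR(v,v)\ll U^{n-1}/|v|$. These terms contribute $O((UV)^{n-1})$ to the sum, which is $O(\Sigma/K)$.

From now on $v,v'$ are independent. Let $g$ be the greatest common divisor of the coordinates of $v\wedge v'$. The lattice $\Lambda$ of integral vectors orthogonal to $v$ and $v'$ has rank $n-2$ and covolume
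$$H=|v\wedge v'|/g\ll V^2.$$
Call the pair \emph{soluble} if the system $\ip uv=\ip u{v'}=q$ has an integral solution. The expected value of $\RR$ is
$$\MM(v,v')=\frac{1_{\mathrm{soluble}}}H\int_{\ip uv=\ip u{v'}=q}\Psi(u/U)\,du.$$
All the successive minima of $\Lambda$ are $\ll H\ll KU$. Therefore
\begin{equation}\label{trivial}
\MM\ll1_{\mathrm{soluble}}\,U^{n-2}/H,\qquad\RR\ll1_{\mathrm{soluble}}\,K^{n-2}U^{n-2}/H.
\end{equation}

Finally, put
$$G=\begin{pmatrix}v_1&v_2\\v_1'&v_2'\end{pmatrix},\qquad D=|\det G|.$$
By the divisor bound, each value of $D$ arises from $O(q^\eps V^2)$ matrices $G$.

\begin{Lemma}[Degenerate pairs]\label{degenerate}
A pair is soluble if and only if $g$ divides $q(v'-v)$. For $1\leq T\leq V$, the sum of $1/H$ over the soluble pairs satisfying at least one of
$$H\ll V^2/T,\qquad g>T,\qquad D\leq2V^2/T^2$$
is $O(q^\eps V^{2n-2}/T)$. For $T=1$ this includes all soluble pairs.
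\end{Lemma}

\begin{proof}
Write $v'-v=lw$, with $w$ primitive and $l\geq1$. Let $\Lambda_w$ be the orthogonal projection of $\Z^n$ to $w^\perp$. Write the projection of $v$ as $g_0z$, with $g_0\geq1$ and $z$ primitive in $\Lambda_w$. Then $g=lg_0$ and $H=|w||z|$. The integral vectors orthogonal to $w$ form the dual lattice of $\Lambda_w$, so the pair is soluble exactly when $g_0\mid q$. This proves the first statement.

The lattice $\Lambda_w$ has covolume $1/|w|$ and is generated by vectors of length at most $1$. It therefore has $O(|w|X^{n-1})$ points of length at most $X$ when $X\geq1$. When $X<1$ it has $O(|w|X)$ nonzero such points. Indeed, if there is one, translating by its multiples places $\gg1/X$ disjoint copies of the ball of radius $X$ in the unit ball. Also $|z|\geq1/|w|$. Hence
$$\sum_{0<|z|\leq X}|z|^{-1}\ll|w|(X^{n-2}+\log V).$$

Given $w$ and $z$, there are $O(q^\eps V^2/|w|^2)$ soluble pairs, as one sees by choosing $g_0$, $l$ and $v$ in turn. If $H\ll V^2/T$, then $|z|\ll\min(V,V^2/(T|w|))$. Such pairs contribute
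$$\ll q^\eps\sum_{0<|w|\ll V}\frac{V^2}{|w|^2}\Bigl(\frac{V^{n-1}}{T|w|}+1\Bigr)\ll q^{2\eps}\Bigl(\frac{V^{2n-2}}T+V^n\Bigr),$$
which is acceptable. This covers the pairs with $g>T$ as well. There are $O(q^\eps V^{2n}/T^2)$ pairs with $D\leq2V^2/T^2$, and those not already covered have $1/H\leq T/V^2$.
\end{proof}

\subsection{Poisson summation}\label{poisson}
Fix a smooth even function $\psi:\R\to[0,1]$ which vanishes on $[-1,1]$ and equals $1$ outside $[-2,2]$. For $1\leq Q\leq V$, put $\psi_Q=\psi(Q^2D/V^2)$.

When $D\neq0$, a solution $u$ is determined by $\pi(u)=(u_0,u_3,\dots,u_d)\in\Z^{n-2}$. Consider the group $Y=\Z^2/G\Z^2$, of order $D$. The set $\mathcal S$ of values of $\pi(u)$ is defined by the equation
$$\sum_{i\neq1,2}u_i\,(v_i,v_i')=(q,q)\quad\text{in }Y.$$
The elements $(v_i,v_i')$ generate a subgroup of index $g$ in $Y$. Thus $\mathcal S$ is empty, or consists of $gD^{n-3}$ classes modulo $D$.

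Solving the two linear equations for $u_1,u_2$, we may write
$$\psi_Q\Psi(u/U)=F(\pi(u)/U;\ v/V,v'/V).$$
The function $F$ is smooth, and has bounded support in its first variable. Its derivatives of order $k$ are $O_k(Q^{O(k)})$, and those in the first variable alone are $O_k(Q^{2k})$. Poisson summation in that variable gives
\begin{equation}\label{expansion}
\psi_Q\RR=\frac{U^{n-2}}D\sum_{\nu\in\Z^{n-2}}S_\nu\,\widehat F\Bigl(\frac{\nu U}D;\frac vV,\frac{v'}V\Bigr),\qquad S_\nu=D^{3-n}\sum_{t\in\mathcal S\bmod D}e\Bigl(\frac{\nu\cdot t}D\Bigr).
\end{equation}
Here $|S_\nu|\leq S_0=g\,1_{\mathrm{soluble}}$, and the term $\nu=0$ is $\psi_Q\MM$. Since $\mathcal S$ is invariant under $\pi(\Lambda)$, we have $S_\nu=0$ unless $\nu\cdot\pi(\Lambda)\subset D\Z$.

\begin{Lemma}[Nonzero frequencies]\label{weil}
Let $Q$ be at most a sufficiently small power of $V$. Let $0<|\nu|\leq Q^4$ and $1\leq g_*\leq Q^{4n}$. Let $W$ have $C^4$ norm $\ll Q^{O(1)}$, and suppose that $W(v/V,v'/V)$ vanishes for $D<V^2/Q^2$. Then
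$$\sum_{v,v':\ g=g_*}\beta(v)\overline{\beta(v')}S_\nu\,W(v/V,v'/V)\ll Q^{O(1)}V^{2n-1/25}.$$
\end{Lemma}

\begin{proof}
\emph{Case 1: $n\geq4$.} If $S_\nu\neq0$, then $u\mapsto\nu\cdot\pi(u)/D$ is a nonzero integer-valued linear form on $\Lambda$, of norm at most $Q^6/V^2$. The last minimum of $\Lambda$ is thus at least $V^2/Q^6$. Since $\Lambda$ has rank at least $2$ and covolume $O(V^2)$, it contains a nonzero vector of length $O(Q^6)$. Only $O(Q^{O(1)}V^{n-1})$ vectors $v$ are orthogonal to such a vector, and the trivial bound suffices.

\emph{Case 2: $n=3$.} Fix $G$. Then $S_\nu1_{g=g_*}$ is a function $k(z)$ of the class $z$ of $(v_0,v_0')$ in $Y$, namely
$$k(z)=1_{[Y:\langle z\rangle]=g_*}\sum_{\substack{t\bmod D\\tz=(q,q)}}e(\nu t/D),\qquad|k|\leq g_*.$$
Write $D=D_1D_2$, where $D_2$ is the product of the primes which divide $D$ exactly once and do not divide
$$2g_*\nu q\,\gcd(v_1,v_2)\gcd(v_1',v_2')\gcd(v_1-v_1',v_2-v_2').$$
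For $p\mid D_2$, the $p$-part of $Y$ is isomorphic to $\mathbb F_p$, and the images of $(1,0)$, $(0,1)$ and $(q,q)$ in it are nonzero. By the Chinese remainder theorem, $k$ is the product of a function on a group of order $D_1$, bounded by $g_*$, and of the functions
$$z_p\longmapsto1_{z_p\neq0}\,e(c_pz_p^{-1}/p),\qquad c_p\in\mathbb F_p^\times,\quad p\mid D_2.$$

We may assume that $V$ is large and that $g_*|\nu|\leq V^{1/20}$. If $D_1>V^{1/2}$, then one of five numbers exceeds $V^{1/12}$: the squarefull part of $D$, or $\gcd(D,q)$, or one of the three greatest common divisors displayed above. The first two possibilities allow $O(V^{2-1/24})$ values of $D$. Each of the others allows $O(V^{4-1/12})$ matrices. So there are $O(V^{4-1/25})$ such matrices $G$, and we bound their contribution trivially.

Suppose now that $D_1\leq V^{1/2}$. We separate $v_0$ from $v_0'$ in $W$ by Fourier inversion, at a cost $Q^{O(1)}$. It remains to bound
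$$\mathcal T=\sum_{|i|,|j|\leq CV}\beta_1(i)\beta_2(j)k(i,j),\qquad|\beta_1|,|\beta_2|\leq1.$$
Two applications of Cauchy's inequality give
$$|\mathcal T|^4\ll V^4\sum_{|b|,|b'|\leq2CV}\Bigl|\sum_{z\in\square}k_{b,b'}(z)\Bigr|,$$
where $\square\subset\Z^2$ is a rectangle with sides $O(V)$, depending on $b,b'$, and
$$k_{b,b'}(z)=k(z)\,\overline{k(z+(b,0))}\,\overline{k(z+(0,b'))}\,k(z+(b,b')).$$

The characters $\chi$ of $Y$ correspond to points of $\R^2/\Z^2$ which are $\gg1/V$ apart, because $\|G\|\ll V$. Hence $\sum_\chi|\sum_{z\in\square}\chi(z)|\ll V^2\log^2V$. Completing the sum and using $D\geq V^2/Q^2$, we get
$$\sum_{z\in\square}k_{b,b'}(z)\ll Q^2\log^2V\,\max_\chi\Bigl|\sum_{z\in Y}k_{b,b'}(z)\chi(z)\Bigr|.$$
The complete sum factors. At a prime $p\mid D_2$ with $p\nmid bb'$, its phase is
$$c_p\Bigl(\frac1z-\frac1{z+y}-\frac1{z+y'}+\frac1{z+y+y'}\Bigr)+c'z,\qquad y,y'\in\mathbb F_p^\times.$$
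This has a simple pole at $0$, with residue $c_p$ or $2c_p$. By Weil's theorem \cite{We,Bo}, an additive character sum over $\mathbb F_p$ whose phase is a rational function of bounded degree with a simple pole is $O(\sqrt p)$. Estimating the other factors trivially, we find that the complete sum is
$$\ll q^\eps g_*^4D_1\bigl(D_2\gcd(D_2,bb')\bigr)^{1/2}\ll q^\eps g_*^4V^{5/4}\gcd(D_2,bb')^{1/2}.$$
The last factor is $O(q^\eps)$ on average over $bb'\neq0$. The terms with $bb'=0$ contribute $O(g_*^4V^3)$ to the sum over $b,b'$. Thus $|\mathcal T|^4\ll q^\eps Q^{O(1)}V^{29/4}$, so that $\mathcal T\ll Q^{O(1)}V^{2-1/6}$. Summing over $G$ proves the lemma.
\end{proof}

\subsection{Replacing the count by its expected value}
Let $Q=V^{c_1}$, where $c_1>0$ is small in terms of $n$, and suppose that $K\leq Q^{1/n}$. We claim that
\begin{equation}\label{stepA}
\sum_{v,v'}\beta(v)\overline{\beta(v')}\,(\RR-\MM)\ll q^\eps\Sigma/K.
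\end{equation}
By \eqref{trivial} and Lemma \ref{degenerate}, inserting the factor $\psi_Q$ costs $O(q^\eps K^{n-2}\Sigma/Q)$. We are left with the terms $\nu\neq0$ of \eqref{expansion}, in which
$$|S_\nu|/D\ll1_{\mathrm{soluble}}\,Q^2/H,\qquad\widehat F\ll_k\min(1,(Q^3/|\nu|)^k).$$
By Lemma \ref{degenerate} with $T=1$, the terms with $|\nu|>Q^4$ contribute $O(q^\eps\Sigma/Q)$. By the same lemma with $T=Q^{4n}$, so do the terms with $|\nu|\leq Q^4$ and $g>Q^{4n}$.

To the rest we apply Lemma \ref{weil}, taking for $W$ the function $(V^2/D)\widehat F$ times a fixed cutoff. They contribute $O(Q^{O(1)}V^{-1/25}\Sigma)$. This proves \eqref{stepA} when $c_1$ is small enough.

\subsection{The expected value}
Let $T\geq1$ be at most a small power of $V$. In the sum of $\beta(v)\overline{\beta(v')}\MM$ we insert $\psi_T$ and discard the pairs with $g>T$. By \eqref{trivial} and Lemma \ref{degenerate}, this costs $O(q^\eps\Sigma/T)$; note that no power of $K$ is lost. By \S\ref{poisson}, what remains is
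\begin{equation}\label{stepB}
\frac{U^{n-2}}{V^2}\sum_{g_*\leq T}g_*\sum_{\substack{g=g_*\\g_*\mid q(v'-v)}}\beta(v)\overline{\beta(v')}W(v/V,v'/V),
\end{equation}
where $\|W\|_{C^4}\ll T^{O(1)}$ and $W$ vanishes near $D=0$. We expand
$$1_{g=g_*}=\sum_l\mathrm{M\ddot ob}(l)\,1_{g_*l\mid v\wedge v'},$$
where $\mathrm{M\ddot ob}$ is the M\"obius function.

For $T_1\leq V$, there are $O(q^\eps V^{2n}/T_1)$ pairs with $D\neq0$ and $g>T_1$. Indeed, given $G$ there are $O(q^\eps)$ choices for $g\mid D$. Given also $v_0$, the integer $v_0'$ is determined modulo $g/\gcd(g,v_1,v_2)$. Finally, $\gcd(v_1,v_2)$ is $O(\log V)$ on average. So if $T_1$ is a large fixed power of $T$, the terms with $l>T_1$ contribute $O(q^\eps\Sigma/T)$ to \eqref{stepB}.

For $l\leq T_1$, fix $v'$. The conditions on $v$ depend only on its class modulo $g_*l$. By \eqref{star}, these terms contribute $O(T^{O(1)}\|\beta\|_*\Sigma)$.

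Returning to \eqref{CS}, we have shown that
$$|\BB_q(\alpha,\beta)|^2\ll q^{2n-2+\eps}\bigl(K^{-1}+T^{-1}+T^{O(1)}\|\beta\|_*\bigr).$$
We take for $T$ a small fixed power of $\max(1,(K^{-1}+\|\beta\|_*)^{-1})$. This proves Theorem \ref{bilinear}. \qed

\section{Comparison of neighbouring denominators}\label{compare}

\begin{Proposition}\label{neighbours}
For every sufficiently small $\gamma>0$ there is $\delta_2>0$ such that
$$\E_{q'}\omega-\E_q\omega\ll q^{-\delta_2}\qquad(q\leq q'\leq q+q^{1-2\gamma}),$$
uniformly in $\omega$.
\end{Proposition}

The proof occupies this section. With $c$ as in Theorem \ref{bilinear}, put
$$\eta=c/20,\qquad U_0=q^{2/3-2\eta},\qquad\tau=q^{-\gamma}.$$
We assume that $\gamma\leq\min(\eta,\delta_1/20)$ and that $q$ is large.

\subsection{Cutting the expansion}
For $x\in\Omega_{q'}$, let $M$ be the shortest prefix of its expansion with $u_0(M)>U_0$. It exists, because the whole expansion has $u_0=q'$. Put $v=M^{-1}x$. We call $x$ \emph{exceptional} if the last quotient of $M$ exceeds $q^\eta$, or if $v\notin\mathcal C^\circ$.

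There are $O(q^{d-\eta})$ exceptional points. In the first case, let $u'$ and $v'$ be the top row and the remaining vector one step earlier. If $u_0'\asymp X$, then $1\leq v_1'\ll q^{1-\eta}/X$ by \eqref{comparable}. There are thus $O(q^{d-d\eta})$ choices for $(u_i',v_i')_{i\geq1}$. They determine the positive integer $u_0'v_0'$, since $\ip{u'}{v'}=q'$. We conclude by the divisor bound and Lemma \ref{dual}, summing over dyadic $X$.

Otherwise $u_0\asymp X$ with $X\ll q^{2/3}$, and $v$ lies on a face of $\mathcal C$. If $v_d=0$, or $v_i=v_{i+1}$ with $i\geq1$, the same argument gives $O(q^\eps X^d(q/X)^{d-1})$ points. If $v_0=v_1$, we get this bound by applying the divisor bound to $(u_0+u_1)v_0$.

Now let $U=2^iU_0$, for $i\geq0$ and $U\leq2q^\eta U_0$. Put $V=q/U$ and $K=V^2/U$, so that
$$q^{3\eta}/8\leq K\leq q^{6\eta}\leq V^c.$$
For $U<u_0\leq2U$, let $\alpha_U(u)$ be the sum of $\omega(M)$ over the words with top row $u$ whose last quotient is at most $q^\eta$ and whose proper prefixes all have $u_0\leq U_0$. For other $u$, put $\alpha_U(u)=0$. By Lemma \ref{dual}, $\alpha_U\ll1$.

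Let $\beta_U(v)=1_\PP(v)\omega(v)\phi_0(v_0/V)$, where $\phi_0\in C_c^\infty(0,\infty)$ equals $1$ on $[1/(2n),2]$. Any word counted by $\alpha_U(u)$, together with any $v\in\PP$ with $\ip uv=q'$, arises from exactly one non-exceptional point, namely $x=Mv$. By \eqref{comparable},
\begin{equation}\label{cut}
\sum_{x\in\Omega_{q'}}\omega(x)=\sum_U\BB_{q'}(\alpha_U,\beta_U)+O(q^{d-\eta}).
\end{equation}
The functions $\alpha_U$ and $\beta_U$ do not depend on $q'$. We fix $U$ and drop the subscript.

\subsection{The smooth model}
Let $\phi_1\geq0$ be an even smooth function on $\R^n$, of compact support and integral $1$. Put
$$\Theta(y)=\frac{\zeta(n)}{(\tau V)^n}\sum_v\beta(v)\phi_1\Bigl(\frac{y-v/V}\tau\Bigr).$$
It has bounded support, and satisfies $\Theta\ll1$ and $\nabla\Theta\ll1/\tau$. Let $\beta^\sharp(v)=\Theta(v/V)$ for primitive $v$, and $\beta^\sharp(v)=0$ otherwise. Put $\beta^\flat=\beta-\beta^\sharp$.

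Let $\|W\|_{C^4}\leq1$, and let $b$ be a primitive class modulo $r$. M\"obius inversion gives, uniformly in $r$,
\begin{align*}
\sum_{v\equiv b\bmod r}\beta^\sharp(v)W(v/V)&=\frac{V^n}{\zeta(n)J_n(r)}\int\Theta W+O(V^{n-1}/\tau)\\
&=\frac1{J_n(r)}\sum_v\beta(v)W(v/V)+O(\tau V^n).
\end{align*}
By Proposition \ref{average}(1), the corresponding sum for $\beta$ satisfies the same estimate. Both sums vanish if $b$ is not primitive. So $\|\beta^\flat\|_*\ll\tau$, and Theorem \ref{bilinear} yields
\begin{equation}\label{flat}
\BB_{q'}(\alpha,\beta^\flat)\ll q^{d+\eps}\tau^c.
\end{equation}

\begin{Lemma}\label{sharp}
Put $I(t)=\sum_u\alpha(u)|u|^{-1}\int_{\ip uv=t}\Theta(v/V)\,dv$. Then
$$\BB_{q'}(\alpha,\beta^\sharp)=\frac{J_d(q')}{q'^d}I(q')+O(q^{d+\eps}K^{-1/2}\tau^{-1}).$$
Moreover, $I(t)\ll q^d$ and $I'(t)\ll q^{d-1}/\tau$.
\end{Lemma}

\begin{proof}
The last two bounds follow from those for $\Theta$.

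For $u$ in the support of $\alpha$, the lattice $u^\perp\cap\Z^n$ has rank $d$ and covolume $|u|\asymp U$. Let $\lambda(u)$ be its last minimum; the other minima are $O(\sqrt U)$. If $\lambda(u)>\lambda$, then $u$ is orthogonal to a primitive vector $w$ with $|w|\ll(U/\lambda)^{1/(d-1)}$. Each such $w$ accounts for $O(U^d/|w|)$ vectors $u$, so there are $O(U^d(U/\lambda)^{d/(d-1)})$ in all. Summing over dyadic $\lambda\geq U^{1/d}$, we find that
\begin{equation}\label{minima}
\sum_u\lambda(u)\ll U^{n+1/d}\leq U^n\sqrt U.
\end{equation}

For $X\geq\sqrt U$ and $t\in\Z$ we have
$$\sum_{\ip uv=t}\Theta(v/X)=\frac1{|u|}\int_{\ip uv=t}\Theta(v/X)\,dv+O\Bigl(\frac{X^{d-1}\lambda(u)}{\tau U}\Bigr).$$
If $\lambda(u)\leq X$, this follows by tiling the hyperplane with cells of diameter $O(\lambda(u))$. If $\lambda(u)>X$, both the sum and the main term are $O(X^{d-1}\lambda(u)/U)$, by \S\ref{notation}.

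We remove the condition that $v$ be primitive by M\"obius inversion over the divisors $l$ of $q'$. For $l\leq\sqrt K$ we use the last display, with $X=V/l$ and $t=q'/l$. Summed against $\alpha$, the main term is $l^{-d}I(q')$. By \eqref{minima}, the error is $O(q^dK^{-1/2}/\tau)$.

For $l>\sqrt K$, the vector $v/l$ lies in a ball of radius $O(\sqrt U)$. By \S\ref{notation} and \eqref{minima}, the number of pairs $(u,v)$ is then $O(U^{3d/2})=O(q^dK^{-d/2})$. Summing over $l$ proves the lemma.
\end{proof}

\subsection{Conclusion}
Combining \eqref{size}, \eqref{cut}, \eqref{flat} and Lemma \ref{sharp}, we obtain
$$\E_{q'}\omega=d!\,q'^{-d}\sum_UI_U(q')+O(q^{-c\gamma/3}).$$
As $q'$ runs over $[q,q+\tau^2q]$, the main term changes by $O(\tau\log q)$. This proves Proposition \ref{neighbours}. \qed

\section{Proofs of Theorem \ref{main} and its corollaries}\label{proofs}

\subsection{Proof of Theorem \ref{main}}
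Keep $\gamma$ and $\tau$ as in \S\ref{compare}. Choose $\phi\geq0$ supported in $[1,1+\tau^2]$, with $\int\phi\asymp\tau^2$ and $\|\phi\|_{C^4}\ll\tau^{-8}$. All but a proportion $O(1/q)$ of each $\Omega_{q'}$ with $q'\geq q$ lies in $\PP$. Proposition \ref{neighbours} therefore gives
$$\E_q\omega=\frac{\sum_{x\in\PP}\omega(x)\phi(x_0/q)}{\sum_{x\in\PP}\phi(x_0/q)}+O(q^{-\delta_2}).$$
We evaluate both sums by Proposition \ref{average}(2). The denominator is $\asymp\tau^2q^n$, and the error terms are smaller than this by a factor $\tau^{-10}q^{-\delta_1}\leq q^{-\delta_1/2}$. Also $\tilde\phi(n-\kappa)=\tilde\phi(n)(1+O(\tau^2))$. The theorem follows, with $A=R/R(1)$. \qed

\subsection{Proof of Corollary \ref{steps}}
Take the constant weight $\omega=e^w$, and write $A(w)$, $\kappa(w)$ and $\lambda(s)=\lambda(s,1)$. The pole is determined by $e^w\lambda(n-\kappa)=1$, so $\kappa$ extends holomorphically to a disc about $w=0$. So does $A$, because the series over roots converges for $\sigma>n-1$ and $L(z)\ll\log2z_0$. Differentiating, we find
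$$-\kappa(w)=\mu w+\tfrac12\varsigma^2w^2+O(w^3),\qquad\varsigma^2=\mu^3(\log\lambda)''(n).$$

We check that $\varsigma^2>0$. For real $s$ near $n$, let $f_s>0$ be an eigenfunction for $\lambda(s)$, analytic in $s$, with $f_n=\varphi$. The numbers
$$p_a=\frac{(m+x_j)^{-s}f_s(h_ax)}{\lambda(s)f_s(x)}$$
have sum $1$. Differentiate this identity twice at $s=n$, and integrate against $\varphi\,dx$. The terms containing $\partial_s^2\log f_s$ cancel, because $\LL_0$ preserves integrals. What remains is
$$(\log\lambda)''(n)=\int_\Delta\sum_ap_a\,(\partial_s\log p_a)^2\,\varphi\,dx.$$
This is positive, since $\partial_s\log p_a=-\log m+O(1)$.

The function $\E_qe^{wL}-A(w)q^{-\kappa(w)}$ is holomorphic and $O(q^C)$ on a fixed disc about $0$. By Theorem \ref{main} it is $O(q^{-\delta})$ on the imaginary diameter. By the two-constants theorem it is $O(q^{-\delta/2})$ on a smaller fixed disc. Cauchy's formula for the derivatives at $0$ now gives (1), with a smaller $\delta$.

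For (2), we write
$$\Prob_q(L=k)=\frac1{2\pi}\int_{-\pi}^{\pi}e^{-ik\theta}\,\E_qe^{i\theta L}\,d\theta.$$
Outside a small fixed neighbourhood of $0$, the integrand is bounded by a negative power of $q$, by Theorem \ref{main} and compactness. Inside it,
$$\E_qe^{i\theta L}=q^{i\mu\theta-\varsigma^2\theta^2/2}+O\bigl((|\theta|+|\theta|^3\log q)\,q^{-\varsigma^2\theta^2/4}+q^{-\delta}\bigr).$$
Integration gives (2). Part (3) follows by applying Theorem \ref{main} to the constant weights $e(b/r)$. \qed

\subsection{Proof of Corollary \ref{bounded}}
Let $\omega_Z(m,j)=1_{m\leq Z}$. These weights tend to $1$ as $Z\to\infty$, so $c_Z=A(\omega_Z)\to1$ and $\kappa_Z=\kappa(\omega_Z)\to0$. Since $\omega_Z$ is real and the pole in \S\ref{pole} is unique, both numbers are real. Moreover $\kappa_Z>0$, because $\omega_Z\neq1$. As soon as $c_Z>0$ and $\kappa_Z<\delta$, the main term of Theorem \ref{main} dominates the error. \qed

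\end{document}
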